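\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[Unitary representations and $2$-complexes in $\R^4$]
{Unitary representations and embeddings of $2$-complexes in homology $4$-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Van Kampen's obstruction to embedding a $2$-complex in $\R^4$, and its
refinements by Massey products, do not distinguish the $4$-sphere from other
homology spheres. We use real algebraic sets of unitary representations to
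construct an obstruction that does. Let $X$ be a closed triangulated
$4$-manifold with finite first homology and residually finite fundamental
group. We prove that the $2$-skeleton of its barycentric subdivision embeds
tamely in $\R^4$ if and only if $X$ is homeomorphic to $S^4$. In particular,
there are $2$-complexes which PL embed in a homology $4$-sphere but not in $S^4$.
\end{abstract}

\maketitle

\section{Introduction} \label{introduction}

For $n\neq 2$, whether a finite $n$-complex PL embeds in $\R^{2n}$ is a
question about homology: the answer is given by a single cohomology class,
Van Kampen's obstruction \cite{VK}, \cite{Shapiro}, \cite{Wu}. One consequence
is that for $n\geq 3$ an $n$-complex contained in a homology $2n$-sphere can be
re-embedded in $S^{2n}$. Freedman, Krushkal and Teichner \cite{FKT} found
$2$-complexes that have vanishing Van Kampen obstruction and do not embed in
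$\R^4$. Krushkal \cite{Krushkal} accounted for their examples by a sequence of
obstructions $o_m(K)$, built from Massey products on the boundaries of
$4$-dimensional thickenings. Avramidi and Nguyen Phan \cite{AP} gave
non-embeddable complexes for which this sequence vanishes, and Arone and
Krushkal \cite{AK} developed obstructions based on configuration spaces and
Whitney towers.

The arguments of \cite{FKT}, \cite{Krushkal} and \cite{AP} rest on Alexander
duality and the lower central series, so they still use the ambient manifold
only through its homology. The purpose of this paper is to show that the
embedding problem for $2$-complexes is not a homological one. We construct an
obstruction which detects the fundamental group of the ambient manifold. It
gives what appear to be the first $2$-complexes that embed in a homology
$4$-sphere but not in $S^4$. For $3$-manifolds, smooth examples of this
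phenomenon were found by McDonald \cite{McDonald}, using the instanton theory
of Daemi \cite{Daemi}.

Our main examples are skeleta of manifolds. A closed surface is a sphere
exactly when the graph of a triangulation is planar. Now let $X$ be a closed
connected triangulated $4$-manifold with $H_1(X)$ finite, and let $K$ be the
$2$-skeleton of its barycentric subdivision. We prove that {\em if $\pi_1(X)$ is
residually finite, then $K$ embeds tamely in $\R^4$ if and only if $X$ is
homeomorphic to $S^4$} (corollary \ref{recognition}). Tame embeddings, defined
in section \ref{obstruction}, include all PL embeddings. More precisely,
{\em every tame embedding of $K$ in a homology $4$-sphere is injective on the
fundamental group} (theorem \ref{skeleta}). Non-embeddability of skeleta of
manifolds was known in cases where there is a homological reason for it, see
\cite{KM} and the references there. The essential case here is that of a
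homology sphere $X$. Then Van Kampen's obstruction, all the obstructions
$o_m(K)$, and all obstructions to equivariant maps between configuration spaces
vanish.

The method may be viewed as an analytic continuation of the one in
\cite{Krushkal}. Massey products of $1$-dimensional classes govern the
deformations of the trivial representation of a group. The complement of a
complex $K$ with $H_1(K)=0$ has no second homology, so its trivial
representation is a smooth point of the space of unitary representations.
This space is a compact real algebraic set, and the smooth germ must therefore
continue to a mod $2$ cycle. A degree computation forces the cycle to reach
representations far from the trivial one. In our examples it reaches a
non-trivial representation that kills all meridians, and this is impossible in
a simply connected manifold.

Section \ref{representations} contains the algebraic part of the argument, an
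extension theorem in the spirit of Gerstenhaber and Rothaus \cite{GR}. In
section \ref{obstruction} we derive the embedding obstruction, and show how to
apply it in the presence of local knotting. Section \ref{example} treats a small
example, a relative of those in \cite{FKT}. The theorem on skeleta is proved in
section \ref{manifolds}. In section \ref{homological} we check that the
homological obstructions vanish for these complexes.

The results have three limitations. We do not treat wild embeddings. We use the
barycentric subdivision, rather than an arbitrary triangulation. Finally, some
approximation of $\pi_1(X)$ by unitary groups is needed. Residual finiteness may
be replaced, for example, by soficity or hyperlinearity, but we do not know
whether the assumption can be dropped altogether.

\section{Extension of unitary representations} \label{representations}

Homology has integer coefficients unless indicated otherwise. In this section
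$U$ is one of the groups $U(n)$, $SU(n)$. For a finitely presented group $H$ put
$R(H)=\Hom(H,U)$. Evaluation on generators makes $R(H)$ a compact real algebraic
set. The trivial representation is denoted by $\theta$.

\begin{definition} \label{accessible}
Suppose $H_1(H)\cong\Z^b$, and let $d=b\dim U$. A representation $\rho\in R(H)$
is {\em accessible} if there is a path in $R(H)$ from $\theta$ to $\rho$, each
point of which has a neighborhood in $R(H)$ homeomorphic to $\R^d$.
\end{definition}

If $H$ is free, then $R(H)=U^b$ and every representation is accessible.

\begin{theorem} \label{extension}
Let $\phi\colon H\to G$ be a homomorphism of finitely presented groups which
induces an isomorphism $H_1(H)\to H_1(G)\cong\Z^b$, and suppose $H_2(G)=0$. Then
every accessible representation of $H$ factors through $\phi$. In particular, if
$H$ is free, then every representation $H\to U$ factors through $\phi$.
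\end{theorem}

Under these hypotheses Stallings' theorem \cite{Stallings} says that $\phi$ is an
isomorphism modulo each term of the lower central series. Thus homomorphisms
from $H$ to nilpotent groups factor through $\phi$. For unitary groups the
conclusion is due to Gerstenhaber and Rothaus \cite{GR} in the case when $G$ is
obtained from $H$ by adding equally many generators and relations; see
\cite{DLVW} for applications to $4$-manifolds. In that case accessibility is not
needed. In general it is, as one sees by mapping the binary icosahedral group to
the trivial group. We have no control over the number of relations, since the
complement of a $2$-complex may require $3$-handles.

We begin with the local statement; compare \cite{MW}.

\begin{lemma} \label{local}
Let $G$ be finitely presented, with $H_2(G)=0$, and suppose that
$x_1,\ldots,x_b\in G$ represent a basis of $H_1(G)\cong\Z^b$. Then evaluation on
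$x_1,\ldots,x_b$ is a homeomorphism from a neighborhood of $\theta$ in $R(G)$
onto a neighborhood of the identity in $U^b$.
\end{lemma}

\begin{proof}
Complete the $x_i$ to a generating set by elements $y_1,\ldots,y_m$ of $[G,G]$.
Write $G=\Phi/N$, where $\Phi$ is free on the $x_i$ and $y_j$. The image of $N$
in $H_1(\Phi)$ is the span of the $y_j$, so there are $s_j\in N$ with
$s_j\equiv y_j$ modulo $[\Phi,\Phi]$. Take finitely many normal generators of
$N$, and multiply each by a word in the $s_j$ to move it into $[\Phi,\Phi]$. Call
the results $t_1,\ldots,t_l$. Then the $s_j$ and $t_k$ normally generate $N$.
Since $H_2(G)=0$, Hopf's formula gives
\[ t_k\in N\cap[\Phi,\Phi]=[\Phi,N]. \]

Let $Y\subset U^{b+m}$ be the set of representations of $\Phi$ that kill all the
$s_j$. The differential of $(s_1,\ldots,s_m)\colon U^{b+m}\to U^m$ at the
identity is the projection onto the last $m$ factors. By the implicit function
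theorem, near $\theta$ the set $Y$ is a graph over $U^b$. It remains to show that
the relations $t_k$ hold on $Y$ near $\theta$.

For $\rho\in Y$ put $\delta(\rho)=\max_k\|\rho(t_k)-1\|$, using the operator
norm. The function $\|u-1\|$ on $U$ is subadditive under products, and invariant
under conjugation and inversion. Hence each $r\in N$ satisfies
$\|\rho(r)-1\|\leq C_r\,\delta(\rho)$, with $C_r$ independent of $\rho\in Y$.
Moreover,
\[ \|[u,v]-1\|=\|(u-1)(v-1)-(v-1)(u-1)\|\leq 2\,\|u-1\|\,\|v-1\|. \]
Write each $t_k$ as a product of commutators $[g,r]^{\pm1}$ with $g\in\Phi$,
$r\in N$. These estimates give $\delta(\rho)\leq\epsilon(\rho)\,\delta(\rho)$,
where $\epsilon$ is a finite sum of terms $2C_r\|\rho(g)-1\|$. The function
$\epsilon$ is continuous and vanishes at $\theta$. Thus $\delta=0$ near $\theta$.
\end{proof}

\begin{proof}[Proof of theorem \ref{extension}]
In this proof the homology and cohomology of spaces have coefficients in $\F_2$.
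Let $d=b\dim U$, let $\rho\in R(H)$ be accessible, and let
$p\colon R(G)\to R(H)$ be composition with $\phi$. The group $E\cong(\Z/2)^n$ of
diagonal matrices with entries $\pm1$ acts on both spaces by conjugation, and $p$
is equivariant.

{\em The cycle.} Apply lemma \ref{local} with the $x_i$ chosen in $\phi(H)$. Fix
a finite generating set of $G$, so that $R(G)$ lies in a Euclidean space of
tuples of matrices. Let $\Omega$ be the intersection of $R(G)$ with a small open
ball centered at $\theta$. This is an $E$-invariant semialgebraic set. It is a
$d$-manifold, and $p$ is injective on it. By definition \ref{accessible}, $R(H)$
is a $d$-manifold near $\theta$, so by invariance of domain $p$ is a local
homeomorphism at $\theta$.

Let $Z\subset R(G)$ be the Zariski closure of $\Omega$. It is compact and
$E$-invariant, it contains $\Omega$ as an open subset, and it has dimension $d$
\cite[\S 2.8]{BCR}. In a semialgebraic triangulation of a compact real algebraic
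set of dimension $d$, the sum of all $d$-simplices is a mod $2$ cycle, whose
homology class does not depend on the triangulation \cite{BH},
\cite[\S 11.3]{BCR}. This gives an $E$-invariant class $[Z]\in H_d(Z)$.

On a $d$-manifold, the restriction of a $d$-dimensional homology class to the
local homology groups is a locally constant function with values in $\F_2$.
Interiors of $d$-simplices are dense in $\Omega$, so $[Z]$ restricts to the
generator of $H_d(Z,Z\setminus\theta)$. From now on $p$ denotes the restriction
of $p$ to $Z$. We claim that
\begin{equation} \label{degree}
p_*[Z] \text{ has non-zero image in } H_d(R(H),R(H)\setminus\theta).
\end{equation}
Granting this, local constancy along the path in definition \ref{accessible}
shows that $p_*[Z]$ is also non-zero in $H_d(R(H),R(H)\setminus\rho)$. Hence
$\rho\in p(Z)$, as required.

{\em The degree.} We prove (\ref{degree}) by the localization argument of
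equivariant cohomology, cf.\ \cite{Quillen}. Write $H^*_E$ for Borel cohomology.
It is a module over $H^*(BE)=\F_2[e_1,\ldots,e_n]$, where $e_i$ corresponds to
the $i$-th diagonal entry. The cohomology of $Z$ vanishes above degree $d$, so
the top row of the spectral sequence of the Borel fibration gives integration
along the fiber:
\[ \textstyle\int\colon H^i_E(Z)\longrightarrow H^{i-d}(BE;H^d(Z))
   \longrightarrow H^{i-d}(BE). \]
The second arrow is evaluation on the invariant class $[Z]$. This map is
$H^*(BE)$-linear. For $i=d$ it evaluates the underlying non-equivariant class on
$[Z]$.

The cohomology of the pair $(R(H),R(H)\setminus\theta)$ is a single copy of
$\F_2$, in degree $d$. Its generator therefore lifts to a class
$\tau\in H^d_E(R(H),R(H)\setminus\theta)$. The point $\theta$ is isolated in
$p^{-1}(\theta)$, so $p^{-1}(\theta)=\{\theta\}\sqcup Z_1$ with $Z_1$ compact and
invariant. Accordingly
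\[ p^*\tau=u_0+u_1\in H^d_E(Z,Z\setminus\theta)\oplus H^d_E(Z,Z\setminus Z_1). \]
We use the same letters for the images of these classes in $H^d_E(Z)$. Since $p$
is a local homeomorphism at $\theta$, we have $\int u_0=1$.

No representation in $Z_1$ is diagonal. Indeed, a diagonal representation factors
through $H_1(G)$, so if it is trivial on $\phi(H)$ then it equals $\theta$. Thus
$Z_1$ is covered by finitely many invariant open subsets of $Z$, each defined by
the non-vanishing of the real or imaginary part of an off-diagonal entry $(i,j)$
of some generator. On such a set the sign of that number is an equivariant map to
$\{\pm1\}$, with $E$ acting by the product of its $i$-th and $j$-th entries.
Hence $e_i+e_j$ restricts to zero there.

Let $e\in H^*(BE)$ be the product of these non-zero linear forms, one for each
open set. The open sets together with $Z\setminus Z_1$ cover $Z$, so the relative
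cup product gives $e\,u_1=0$ in $H^*_E(Z)$. Then $e\int u_1=0$ in a polynomial
ring, and so $\int u_1=0$. We conclude that $\int p^*\tau=1$, which is
(\ref{degree}).
\end{proof}

\section{Obstructions via representations of the complement} \label{obstruction}

In this section $K$ is a finite $2$-complex, and $\Sigma$ is a {\em homology
$4$-sphere}: a closed oriented topological $4$-manifold with the integral
homology of $S^4$.

\begin{definition}
An embedding $K\to\Sigma$ is {\em tame} if it is piecewise linear with respect to
some PL structure on an open neighborhood of its image.
\end{definition}

Thus $K$ embeds tamely in $\Sigma$ if and only if some PL $4$-dimensional
thickening of $K$ embeds topologically in $\Sigma$. Local flatness is not
required. The next statement is the counterpart, for representations, of the
vanishing of Massey products in \cite[Lemma 3.6]{Krushkal}.

\begin{theorem} \label{thickening}
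Let $M\subset\Sigma$ be a compact connected $4$-manifold with non-empty connected
boundary and with $H_1(M)=0$. Then $H_1(\partial M)$ is free abelian, and every
representation of $\pi_1(M)$ whose restriction to $\pi_1(\partial M)$ is
accessible factors through $\pi_1(\Sigma)$.
\end{theorem}

\begin{proof}
After removing a collar from $M$, the closure $W$ of its complement is a compact
connected manifold. In particular $\pi_1(W)$ is finitely presented. The
Mayer--Vietoris sequence shows that $H_1(\partial M)\to H_1(W)$ is an
isomorphism. By Alexander duality, $H_1(W)\cong H^2(M)$ is free abelian and
$H_2(W)\cong H^1(M)=0$. Hence $H_2(\pi_1W)=0$. Theorem \ref{extension} extends the
representation from $\partial M$ over $W$, and the Seifert--van Kampen theorem
completes the proof.
\end{proof}

Consequently, if a connected complex $K$ with $H_1(K)=0$ embeds tamely in $\R^4$,
then it has a thickening on whose boundary no non-trivial representation of
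$\pi_1(K)$ is accessible. As with $o_m(K)$, the difficulty in using this
obstruction is the choice of the thickening, since the links of vertices may be
knotted arbitrarily. We get around it by removing from $\Sigma$ only a subcomplex
$A$, and using the rest of $K$ to map a known group into the complement. Two
lemmas are needed.

Let $K\subset\Sigma$ be tame. Suppose that two oriented PL disks in $K$ meet only
in a common interior point $v$. They cut the boundary of a small star of $v$ in
two disjoint knots. The linking number of these knots is the {\em local
intersection number} of the disks. If two $2$-cycles in $K$, with coefficients in
$\Z$ or $\F_p$, meet only in finitely many such points, then their intersection
number in $\Sigma$ is the sum of the local numbers weighted by the coefficients.
This sum is zero, because $\Sigma$ is a homology sphere.

\begin{lemma} \label{complement}
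Let $K\subset\Sigma$ be tame, and let $A\subset K$ be a subcomplex with
$H_1(A)=0$. Let $D_1,\ldots,D_r\subset K$ be PL disks. Suppose that $D_i$ meets
$A$ in a single point, which is interior to $D_i$ and near which $A$ is a
surface. Let $k_i$ be the local intersection number at this point, and let
$\mu_i$ be a suitably oriented meridian of $A$ near it. Then
$\pi_1(\Sigma\setminus A)$ has a finitely presented quotient $G$ such that:
\begin{enumerate}
\item linking numbers give an isomorphism $H_1(G)\cong\Hom(H_2(A),\Z)$, and
$H_2(G)=0$;
\item $\partial D_i$ is conjugate in $G$ to $\mu_i^{k_i}$;
\item the inclusion induces an epimorphism $G\to\pi_1(\Sigma)$, whose kernel is
normally generated by meridians of the $2$-simplices of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\pi=\pi_1(\Sigma\setminus A)$. This is the fundamental group of the compact
exterior of $A$, so it is finitely presented. It satisfies (1) by Alexander
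duality, and (3) by general position.

Let $B_i$ be a small star of the point $D_i\cap A$. Then $B_i\cap A$ is the cone
on a knot, so $L_i=\pi_1(B_i\setminus A)$ is a knot group. Let $N\subset\pi$ be
the normal closure of the images of the commutator subgroups $[L_i,L_i]$, and put
$G=\pi/N$. Since the $L_i$ are finitely generated, $G$ is finitely presented.
Since the $B_i$ are balls, (3) passes to $G$.

A nilpotent group with cyclic abelianization is abelian. Hence
$[L_i,L_i]=[L_i,[L_i,L_i]]$, and therefore $N=[\pi,N]$. The exact sequence
\[ H_2(\pi)\to H_2(G)\to N/[\pi,N]\to H_1(\pi)\to H_1(G)\to 0 \]
shows that (1) passes to $G$ as well. Finally, $\partial D_i$ is freely homotopic
in $D_i\setminus A$ to the knot $D_i\cap\partial B_i$, whose class in
$L_i/[L_i,L_i]$ is $\mu_i^{k_i}$. This proves (2).
\end{proof}

A PL surface in a $4$-manifold is locally flat away from finitely many points.
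So all meridians along a connected surface in the manifold part of $A$ are
conjugate, up to inversion.

Let $\Delta$ denote the $2$-skeleton of the $6$-simplex with vertices
$v_1,\ldots,v_7$. The following use of intrinsic linking is taken from
\cite[\S 4]{Krushkal}.

\begin{lemma} \label{odd}
Remove from $\Delta$ the interiors of the triangles $v_1v_2v_3$ and $v_4v_5v_6$.
For any tame embedding of the resulting complex in $\Sigma$, the disks
$v_7*\partial(v_1v_2v_3)$ and $v_7*\partial(v_4v_5v_6)$ have odd local
intersection number at $v_7$.
\end{lemma}

\begin{proof}
The boundary of a small star of $v_7$ meets the complex in a complete graph on
six vertices. By the theorem of Conway--Gordon \cite{CG} and Sachs \cite{Sachs},
the linking numbers of the ten pairs of disjoint $3$-cycles in this graph have
odd sum. Nine of the pairs correspond to triangles $\sigma,\sigma'$ which are
both present in the complex. For these, the spheres $\partial(v_7*\sigma)$ and
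$\partial(v_7*\sigma')$ meet only at $v_7$, so the linking number is zero. The
remaining linking number is therefore odd.
\end{proof}

\section{An example} \label{example}

Let $P$ be the $2$-complex of the presentation
\[ I=\langle x,y\mid r_1,r_2\rangle,\qquad r_1=x^3(xy)^{-2},\quad
   r_2=y^5(xy)^{-2} \]
of the binary icosahedral group. The matrix of exponent sums has determinant
$-1$, so $P$ is acyclic. Remove an open disk from each of the two $2$-cells. The
result $P_0$ has free fundamental group on $x,y$, and its two new boundary
circles $c_1,c_2$ represent $r_1,r_2$.

As in \cite{FKT}, let $C$ be $\Delta$ with the open triangle $v_1v_2v_3$ removed.
Attach two copies $C_1,C_2$ of $C$ to $P_0$, identifying $c_j$ with the circle
$\partial(v_1v_2v_3)$ in $C_j$. Denote the result by $K_P$. Since $C$ is simply
connected, $\pi_1(K_P)=I$ and $H_1(K_P)=0$.

\begin{theorem} \label{small}
The complex $K_P$ PL embeds in a smooth homology $4$-sphere. Every tame embedding
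of $K_P$ in a homology $4$-sphere is injective on $\pi_1$. In particular, $K_P$
has no PL embedding in $\R^4$.
\end{theorem}

\begin{proof}
Let $M$ be a $4$-dimensional handlebody with spine $P$, with one handle for each
cell. Its double $X_P$ is a homology sphere with fundamental group $I$. The
double of each $2$-handle is a copy of $D^2\times S^2$, meeting $P$ in the core
$D^2\times\{pt\}$. Removing the interiors of the two cores from $P$ leaves $P_0$.

Van Kampen \cite{VK} gave a PL immersion of $\Delta$ in $S^4$ whose only double
point lies in the interiors of $v_1v_2v_3$ and $v_4v_5v_6$. Delete a small open
disk in $v_1v_2v_3$ around this point, and remove from $S^4$ a thin open regular
neighborhood of the boundary of that disk. What remains of $S^4$ is
$D^2\times S^2$. It contains $C$, together with an annulus joining
$\partial(v_1v_2v_3)$ to $\partial D^2\times\{pt\}$. Inserting this in place of
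each core embeds $K_P$ in $X_P$.

Now let $K_P\subset\Sigma$ be any tame embedding. Let $A$ be the union of the two
spheres $\partial(v_4v_5v_6v_7)\subset C_j$, and let $D_j\subset C_j$ be the cone
on $c_j$ with apex $v_7$. Apply lemma \ref{complement}. The numbers $k_j$ are odd
by lemma \ref{odd}. Since $P_0$ is disjoint from $A$, we obtain a homomorphism
\[ \phi\colon H=\langle x,y,\nu_1,\nu_2\mid r_1=\nu_1^{k_1},\
   r_2=\nu_2^{k_2}\rangle\longrightarrow G \]
which takes $\nu_j$ to a conjugate of the meridian $\mu_j$. Because $P$ is
acyclic, $H_1(H)$ is free abelian on $\nu_1,\nu_2$. Hence $\phi$ is an
isomorphism on $H_1$.

Take $U=SU(2)$, the group of unit quaternions. Choose unit imaginary quaternions
$u,v$ with scalar product $\cot(\pi/3)\cot(\pi/5)$. This number lies strictly
between $0$ and $1$. For $0\leq t\leq1$ put
\[ x_t=\exp(\pi t\,u/3),\qquad y_t=\exp(\pi t\,v/5). \]
The real part of $x_1y_1$ is zero, so $x_1^3=y_1^5=(x_1y_1)^2=-1$. Thus
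$(x_1,y_1)$ defines a representation $\alpha$ of $I$. It is faithful, since every
non-trivial normal subgroup of $I$ contains the central element $x^3$.

We claim that $r_j(x_t,y_t)\neq-1$ for all $t$. This is clear for $t=0,1$. If
$0<t<1$ and $x_t^3=-(x_ty_t)^2$, then $x_t^3$ commutes with $x_ty_t$, and so with
$y_t$. But $x_t^3$ and $y_t$ are non-central and have different axes. The
argument for $r_2$ is the same.

We may therefore write $r_j(x_t,y_t)=\exp\xi_j(t)$, with $\xi_j$ continuous and
$|\xi_j(t)|<\pi$. Sending $\nu_j$ to $\exp(\xi_j(t)/k_j)$ defines a path $\rho_t$
in $R(H)$ with $\rho_0=\theta$. The exponential map is a diffeomorphism on the
open ball of radius $\pi$, so the $k_j$-th power map is a local diffeomorphism at
$\rho_t(\nu_j)$. Hence near each $\rho_t$ the set $R(H)$ is a graph over an open
subset of $SU(2)^2$. This shows that $\rho_1$ is accessible.

By theorem \ref{extension}, $\rho_1$ factors through $G$. Since
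$\rho_1(\nu_j)=1$, the resulting representation of $G$ kills both meridians, and
it descends to $\pi_1(\Sigma)$. Its composition with
$\pi_1(K_P)\to\pi_1(\Sigma)$ is the faithful representation $\alpha$.
\end{proof}

\section{Skeleta of $4$-manifolds} \label{manifolds}

\begin{definition}
A group is {\em approximable} if it embeds in a quotient of a direct product
$\prod_i U(n_i)$ by some normal subgroup.
\end{definition}

Residually finite groups embed in such a product. Hyperlinear groups, and hence
sofic and amenable groups, embed in metric ultraproducts of unitary groups. So
all of these are approximable.

\begin{theorem} \label{skeleta}
Let $X$ be a closed connected PL $4$-manifold with $H_1(X)$ finite. Let $K$ be the
$2$-skeleton of the barycentric subdivision of a PL triangulation of $X$, and let
$f\colon K\to\Sigma$ be a tame embedding in a homology $4$-sphere. Then $X$ is a
homology sphere, and every homomorphism from $\pi_1(K)=\pi_1(X)$ to a quotient of
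a product of unitary groups factors through
$f_*\colon\pi_1(K)\to\pi_1(\Sigma)$. In particular, $f_*$ is injective if
$\pi_1(X)$ is approximable.
\end{theorem}

In the proof we need to know that certain local intersection numbers are $\pm1$,
and not just odd. This comes from the following fact. It goes back to Baumslag
\cite{Baumslag}, and a version of it was applied to the embedding problem in
\cite{AP}.

\begin{lemma} \label{powers}
Let $G$ be a group with $H_2(G)=0$, and let $a,b\in G$ represent a basis of
$H_1(G)\cong\Z^2$. If $k\neq0$ and $a^kb^k$ is a $k$-th power in $G$, then
$k=\pm1$.
\end{lemma}

\begin{proof}
Otherwise write $k=qm$, where $q>1$ is a power of a prime $p$ not dividing $m$.
Consider the algebra of polynomials over $\F_p$ in non-commuting variables $S,T$,
modulo the terms of degree greater than $q$. The elements with constant term $1$
form a finite $p$-group. By Stallings' theorem, applied to the map from the free
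group on $a,b$ to $G$, there is a homomorphism from $G$ to this group with
$a\mapsto1+S$ and $b\mapsto1+T$. The image of $a^kb^k$ is $1+m(S^q+T^q)$. On the
other hand,
\[ (1+\lambda S+\lambda'T+\cdots)^k=1+m(\lambda S+\lambda'T)^q. \]
If these agree, then the coefficients of $S^q$ and $T^q$ give
$\lambda,\lambda'\neq0$, while the coefficient of $S^{q-1}T$ gives
$\lambda^{q-1}\lambda'=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{skeleta}]
Identify $K$ with $f(K)$. Simplices below are those of the triangulation before
subdivision, and a star denotes the dual cell. The complex $K$ contains the
original $2$-skeleton $K_0$, and also the $2$-skeleton of the dual cell
decomposition. Let $\Gamma\subset K$ be the dual $1$-skeleton; it is a
deformation retract of $X\setminus K_0$. For a triangle $\sigma$, the disk
$\sigma^*$ meets $K_0$ only in the barycenter $\hat\sigma$, and its boundary
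$c_\sigma$ lies in $\Gamma$. Orient $\sigma$ and $\sigma^*$, and let $k_\sigma$ be
their local intersection number in $\Sigma$.

Let $z=\sum z_\sigma\sigma$ and $z'=\sum z'_\sigma\sigma^*$ be cycles, with
coefficients in $\Z$ or $\F_p$. Their intersection number in $\Sigma$ vanishes:
\begin{equation} \label{vanishing}
\sum_\sigma k_\sigma\, z_\sigma\, z'_\sigma=0.
\end{equation}

{\em Step 1: each $k_\sigma$ is odd.} The star of $\hat\sigma$ in the barycentric
subdivision is the cone on the join of the circles $\partial\sigma$ and
$c_\sigma$. Choose three vertices on each circle. This identifies the star with a
subdivision of
\[ v_7*\partial(v_1v_2v_3)*\partial(v_4v_5v_6),\qquad v_7=\hat\sigma. \]
The $2$-skeleton of this complex is contained in $K$. It is the complex of lemma
\ref{odd}, and the two disks in that lemma are $\sigma$ and $\sigma^*$.

It follows from (\ref{vanishing}) that the mod $2$ intersection pairing of $X$ is
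zero, so $H_2(X;\F_2)=0$ by Poincar\'e duality. By the universal coefficient
theorem the finite group $H_1(X)$ has odd order. Hence $X$ is orientable. Orient
it, and from now on choose the orientations so that $\sigma\cdot\sigma^*=1$ in
$X$.

{\em Step 2: $k_\sigma$ does not depend on $\sigma$.} Let $\sigma_1,\sigma_2$ be
two faces of a tetrahedron $\tau$, and let $e$ be their common edge. The cycles
$z=\partial\tau$ and $z'=\partial e^*$ meet only at $\hat\sigma_1$ and
$\hat\sigma_2$. They bound in $X$, so the signs $z_{\sigma_i}z'_{\sigma_i}$ are
opposite. By (\ref{vanishing}), $k_{\sigma_1}=k_{\sigma_2}$. Since $X$ is
connected, all the $k_\sigma$ have a common value $k$.

{\em Step 3: $k=\pm1$.} Take an edge $e$ of a $4$-simplex, and let
$\sigma_0,\sigma_1,\sigma_2$ be the three triangles of this simplex containing
$e$. For $i=1,2$ let $\tau_i$ be the tetrahedron spanned by $\sigma_0$ and
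$\sigma_i$. The complex $A=\partial\tau_1\cup\partial\tau_2$ consists of two
spheres glued along the disk $\sigma_0$. Apply lemma \ref{complement} to $A$ and
the three disks $\sigma_i^*$. In the resulting group $G$, the meridians
$\mu_1,\mu_2$ of $\sigma_1,\sigma_2$ form a basis of $H_1(G)\cong\Z^2$.

The sphere $\partial e^*\subset K$ meets $A$ precisely in the three points
$\hat\sigma_i$. So $\Sigma\setminus A$ contains a thrice punctured sphere, in
which $c_{\sigma_i}$ encircles the $i$-th puncture. Each $c_{\sigma_i}$ is
conjugate in $G$ to $\mu_i^k$. We obtain a relation $w_1^kw_2^k=w_0^k$ in $G$,
where $w_i$ is conjugate to $\mu_i^{\pm1}$. Lemma \ref{powers} gives $k=\pm1$.

Now (\ref{vanishing}) shows that $H_2(X;\F_p)=0$ for every prime $p$. Therefore
$H_2(X)=0$ and $H_1(X)$ is torsion free. As $H_1(X)$ is finite, $X$ is a homology
sphere.

{\em Step 4: extension of representations.} We have $H_1(K_0)=H_1(X)=0$. Apply
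lemma \ref{complement} again, this time to $A=K_0$ and all the disks $\sigma^*$,
and let $G$ denote the new group. The inclusion of $\Gamma$ induces a homomorphism
$\phi$ from the free group $F=\pi_1(\Gamma)$ to $G$.

By Alexander duality in $X$, linking numbers in $X$ give an isomorphism
\[ H_1(\Gamma)\longrightarrow\Hom(H_2(K_0),\Z). \]
Since $H_1(X)=0$, the cycles $c_\sigma$ generate $H_1(\Gamma)$. The linking
number of $c_\sigma$ with a cycle in $K_0$ may be computed using the disk
$\sigma^*$, both in $X$ and in $\Sigma$. The two answers differ by the factor
$k=\pm1$. By lemma \ref{complement}(1), $\phi$ is an isomorphism on $H_1$.

Let $\Pi=\prod_iU(n_i)$, let $N\subset\Pi$ be a normal subgroup, and let
$\alpha\colon\pi_1(K)\to\Pi/N$ be a homomorphism. Since $F$ is free, the
composition $F\to\pi_1(K)\to\Pi/N$ lifts to $\Pi$. By theorem \ref{extension},
each coordinate of the lift factors through $\phi$. Projecting back, we get
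$\rho\colon G\to\Pi/N$ such that $\rho\phi$ is the pull-back of $\alpha$ to $F$.

The loop $c_\sigma$ bounds a disk in $K$, so $\rho(c_\sigma)=1$. In $G$ this loop
is conjugate to a meridian of $\sigma$ or its inverse. Thus $\rho$ kills all
meridians of $K_0$, and descends to $\bar\rho\colon\pi_1(\Sigma)\to\Pi/N$. The
homomorphisms $\bar\rho f_*$ and $\alpha$ agree on the image of $F$, which is all
of $\pi_1(K)$.
\end{proof}

\begin{corollary} \label{recognition}
Let $X$ and $K$ be as in theorem \ref{skeleta}, and suppose that $\pi_1(X)$ is
approximable, for example residually finite. Then $K$ embeds tamely in $\R^4$ if
and only if $X$ is homeomorphic to $S^4$.
\end{corollary}

\begin{proof}
If $K$ embeds tamely in $S^4$, then $X$ is a simply connected homology sphere by
theorem \ref{skeleta}. By Freedman's theorem \cite{Freedman} it is homeomorphic to
$S^4$. Conversely, a homeomorphism $X\to S^4$ restricts to a tame embedding of
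$K$, and this embedding misses a point.
\end{proof}

To rule out an embedding in $\R^4$ it is enough that $\pi_1(X)$ have one
non-trivial approximable quotient. The next corollary says that no single
homology sphere contains all of these complexes.

\begin{corollary}
For every homology $4$-sphere $\Sigma$ there is a finite $2$-complex which PL
embeds in some smooth homology $4$-sphere, but has no tame embedding in $\Sigma$.
\end{corollary}

\begin{proof}
Suppose $\pi_1(\Sigma)$ has $g$ generators. Let $X$ be the connected sum of $g+1$
copies of the homology sphere $X_P$ of section \ref{example}. The conjugates of
the faithful representation of $I$ form a $3$-dimensional set, so
$\Hom(\pi_1X,SU(2))$ has dimension at least $3g+3$. Hence it is not the image of
$\Hom(\pi_1\Sigma,SU(2))\subset SU(2)^g$ under a polynomial map. By theorem
\ref{skeleta}, the corresponding complex $K$ has no tame embedding in $\Sigma$.
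\end{proof}

\begin{remark}
By general position, $K$ can be isotoped off any finite graph in $X$. This shows
that a condition on $H_1(X)$ is necessary: for $X=S^1\times S^3$ the complex $K$
embeds in $S^1\times\R^3\subset\R^4$, compare \cite{KM}. It also shows that the
complement of a finite graph in $X_P$ never embeds topologically in $S^4$. For
example, the exterior $M$ of the dual $1$-skeleton of $X_P$ does not, although
$H_1(M)=0$, the intersection pairing of $M$ is trivial, and $\partial M$ is a
connected sum of copies of $S^1\times S^2$.
\end{remark}

\section{A note on homological obstructions} \label{homological}

It remains to justify the claims made in the introduction about other
obstructions. The proof of \cite[Lemma 3.6]{Krushkal} uses the ambient space only
through Alexander duality. So if $H_1(K)=0$ and $K$ PL embeds in a homology
$4$-sphere, then its regular neighborhood has trivial intersection pairing, and
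all Massey products of $1$-dimensional classes on the boundary vanish. Thus
$0\in o_m(K)$ for every $m$, and a single thickening serves for all $m$.

A second family of obstructions is proposed in \cite[\S 5]{Krushkal}. Let $C^m(Y)$
be the space of ordered $m$-tuples of distinct points of $Y$, with the free action
of the symmetric group $S_m$. An embedding $K\to\R^{2n}$ induces equivariant maps
$C^m(K)\to C^m(\R^{2n})$ for all $m$. By a standard argument, so does an embedding
in a homology sphere.

\begin{lemma} \label{configurations}
Let $n\geq2$, and let $K$ be a finite $n$-complex embedded in a closed PL manifold
$X$ with the homology of $S^{2n}$. Then for every $m$ there is an
$S_m$-equivariant map $C^m(K)\to C^m(\R^{2n})$.
\end{lemma}

\begin{proof}
Remove from $X$ a point not in $K$. The result $Y$ is an acyclic manifold. Choose
an open ball $\R^{2n}\subset Y$. By Poincar\'e duality the inclusion
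$(\R^{2n})^m\subset Y^m$ induces an isomorphism in cohomology with compact
supports. The diagonals stratify $Y^m$, with open stratum $C^m(Y)$ and with the
other strata homeomorphic to $C^j(Y)$ for $j<m$. The inclusion respects these
stratifications. By induction on $m$ and the five lemma,
$C^m(\R^{2n})\subset C^m(Y)$ is an isomorphism in cohomology with compact
supports, and hence in homology.

The relative chain complex of this pair is then an acyclic complex of free
$\Z[S_m]$-modules. So the equivariant cohomology of the pair vanishes with
coefficients in any $\Z[S_m]$-module. Since $C^m(\R^{2n})$ is simply connected,
obstruction theory gives an equivariant map $C^m(Y)\to C^m(\R^{2n})$. Restrict it
to $C^m(K)$.
\end{proof}

For $m=2$ the lemma implies that Van Kampen's obstruction vanishes
\cite[Theorem 5.1]{Krushkal}. In particular, for $n\geq3$ the $n$-skeleton of any
triangulated homology $2n$-sphere PL embeds in $\R^{2n}$. So corollary
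\ref{recognition} has no analogue for middle-dimensional skeleta in higher
dimensions.

\begin{remark}
The obstruction of this paper disappears after multiplication by an interval. A
smooth homology $4$-sphere $X$ bounds a contractible manifold \cite{Kervaire},
whose double is PL homeomorphic to $S^5$. Hence $X\times[0,1]$ PL embeds in $S^5$.
Thus $K_P\times[0,1]$ PL embeds in $\R^5$, although $K_P$ does not PL embed in
$\R^4$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AK} G. Arone and V. Krushkal, {\em Embedding obstructions in $\R^d$ from
the Goodwillie--Weiss calculus and Whitney disks}, Asian J. Math. 27 (2023).

\bibitem{AP} G. Avramidi and T. T. Nguyen Phan, {\em Fungible obstructions to
embedding $2$-complexes}, arXiv:2105.10984.

\bibitem{Baumslag} G. Baumslag, {\em Residual nilpotence and relations in free
groups}, J. Algebra 2 (1965), 271--282.

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, {\em Real algebraic geometry},
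Springer, 1998.

\bibitem{BH} A. Borel and A. Haefliger, {\em La classe d'homologie fondamentale
d'un espace analytique}, Bull. Soc. Math. France 89 (1961), 461--513.

\bibitem{CG} J. H. Conway and C. McA. Gordon, {\em Knots and links in spatial
graphs}, J. Graph Theory 7 (1983), 445--453.

\bibitem{Daemi} A. Daemi, {\em Chern--Simons functional and the homology cobordism
group}, Duke Math. J. 169 (2020).

\bibitem{DLVW} A. Daemi, T. Lidman, D. S. Vela-Vick and C.-M. M. Wong, {\em Ribbon
homology cobordisms}, arXiv:1904.09721.

\bibitem{Freedman} M. H. Freedman, {\em The topology of four-dimensional
manifolds}, J. Differential Geom. 17 (1982), 357--453.

\bibitem{FKT} M. H. Freedman, V. S. Krushkal and P. Teichner, {\em Van Kampen's
embedding obstruction is incomplete for $2$-complexes in $\R^4$}, Math. Res. Lett.
1 (1994), 167--176.

\bibitem{GR} M. Gerstenhaber and O. S. Rothaus, {\em The solution of sets of
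equations in groups}, Proc. Nat. Acad. Sci. U.S.A. 48 (1962), 1531--1533.

\bibitem{Kervaire} M. A. Kervaire, {\em Smooth homology spheres and their
fundamental groups}, Trans. Amer. Math. Soc. 144 (1969), 67--72.

\bibitem{KM} D. Kishimoto and T. Matsushita, {\em On the embeddability of skeleta
of manifold triangulations}, arXiv:2410.17523.

\bibitem{Krushkal} V. S. Krushkal, {\em Embedding obstructions and $4$-dimensional
thickenings of $2$-complexes}, Proc. Amer. Math. Soc. 128 (2000);
arXiv:math/0004058.

\bibitem{MW} J. March\'e and M. Wolff, {\em The parallelogram identity on groups
and deformations of the trivial character in $SL_2(\mathbb{C})$},
arXiv:1805.06293.

\bibitem{McDonald} C. McDonald, {\em Surface slices and homology spheres},
arXiv:2202.02696.

\bibitem{Quillen} D. Quillen, {\em The spectrum of an equivariant cohomology
ring I}, Ann. of Math. 94 (1971), 549--572.

\bibitem{Sachs} H. Sachs, {\em On a spatial analogue of Kuratowski's theorem on
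planar graphs -- an open problem}, Lecture Notes in Math. 1018, Springer, 1983,
230--241.

\bibitem{Shapiro} A. Shapiro, {\em Obstructions to the imbedding of a complex in a
Euclidean space I}, Ann. of Math. 66 (1957), 256--269.

\bibitem{Stallings} J. Stallings, {\em Homology and central series of groups},
J. Algebra 2 (1965), 170--181.

\bibitem{VK} E. R. van Kampen, {\em Komplexe in euklidischen R\"aumen}, Abh. Math.
Sem. Univ. Hamburg 9 (1933), 72--78, 152--153.

\bibitem{Wu} W.-T. Wu, {\em A theory of imbedding, immersion, and isotopy of
polytopes in a Euclidean space}, Science Press, Peking, 1965.

\end{thebibliography}

\end{document}
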